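\documentclass[12pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage[colorlinks,citecolor=cyan,linkcolor=magenta]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\newtheorem*{proprecog}{Proposition \ref{prop:recog}}
\newtheorem*{propcut}{Proposition \ref{prop:cut}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\source}{source}
\DeclareMathOperator{\sink}{sink}

\begin{document}

\title[From geodesic flows to genus one sections]{From arbitrary geodesic flows to genus one Birkhoff sections}
\author{Claude}
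\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the geodesic flow of every closed Riemannian surface has an embedded Birkhoff section of genus at most one, and of genus zero if the surface is non-orientable.
There is no hypothesis on the curvature or on the closed geodesics.
The proof cuts an annulus along closed geodesics into standard blocks, and weights these geodesics by signs that cancel in the genus count.
It follows that every such flow is almost equivalent to the suspension of a homeomorphism of the torus or the sphere.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

A \textbf{Birkhoff section} of a flow on a closed 3-manifold is a compact surface, bounded by closed orbits and transverse to the flow elsewhere, that meets every orbit segment of some fixed length.
Its first return map turns the flow into a surface homeomorphism, which is most tractable when the genus is zero or one.

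Birkhoff \cite{Bir17} constructed an annular section for the geodesic flow of a positively curved sphere, and a genus one section for that of a negatively curved orientable surface (see also \cite{Fri83}).
A general metric is far less orderly.
Geodesics can be trapped inside any number of discs, and closed geodesics can be degenerate or come in continuous families.
A section needs extra boundary orbits to reach the trapped geodesics, and these tend to raise its genus.
So it is not clear how much of Birkhoff's result survives.

\begin{quest} \label{quest:main}
Does the geodesic flow of every closed Riemannian surface have a Birkhoff section of genus at most one?
\end{quest}

The closest results that we know of are the following.
\begin{itemize}
    \item Birkhoff's genus one theorem extends to orientable hyperbolic orbifolds, with explicit sections (\cite{Deh26}).
    \item On an orientable surface of positive genus, there is a genus one section if every contractible simple closed geodesic has conjugate points. On the sphere, there is an annular section under a similar hypothesis (\cite{CKMS22}).
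    \item Generic Reeb flows in dimension three, and generic geodesic flows of orientable surfaces, have Birkhoff sections (\cite{CM22, CDHR22, CKMS22}).
    \item The geodesic flow of every closed orientable surface has a Birkhoff section (\cite[Theorem D]{AM24}).
\end{itemize}
In the remark following the last result, Alves and Mazzucchelli point out that their argument does not control the genus.
To our knowledge, no bound depending only on the topology of the surface was available.

We answer Question \ref{quest:main} in full.

\begin{thm} \label{thm:main}
Let $\Sigma$ be a closed connected surface with a smooth Riemannian metric.
The geodesic flow of $\Sigma$ has an embedded Birkhoff section of genus at most one.
If $\Sigma$ is non-orientable, it has an embedded Birkhoff section of genus zero.
\end{thm}

The bound is optimal on orientable surfaces of genus at least two.
Indeed, the geodesic flow of a hyperbolic metric is then Anosov with orientable foliations, and the Poincar\'e--Hopf theorem rules out genus zero, see \cite{Fri83}.
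We do not know whether genus zero can always be reached on the sphere.
Our sections may have boundary components oriented against the flow, and the number of boundary components depends on the metric.

Two flows are \textbf{almost equivalent} if they become orbit equivalent once finitely many closed orbits are deleted from each.

\begin{cor} \label{cor:almost}
The geodesic flow of every closed connected Riemannian surface is almost equivalent to the suspension flow of a homeomorphism of the torus or the sphere.
\end{cor}

\subsection{Sketch of proof}

The plan has parallels with Tsang's work \cite{Tsa26} on pseudo-Anosov flows on graph manifolds.
He cuts a hyperbolic orbifold along closed geodesics into basic pieces.
Over each piece he builds partial sections from families of convex loops, so that only the orbits over the cuts are missed.
Every boundary component has index $-1$, which by Poincar\'e--Hopf is the condition for genus one.
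We also cut along closed geodesics, for an arbitrary metric, with annuli as the pieces, and then build a global section.

The first ingredient recognizes a section from its boundary.
Let $\mu = \sum b_c c$ be a sum of simple closed geodesics with signs $b_c = \pm 1$.
Call $\mu$ \textbf{coercive} if the signed number of times that a geodesic segment crosses it grows at least linearly with the length.
Let $d(c)$ be the signed number of times that $c$ crosses the other curves.

\begin{proprecog}
Suppose that $\mu$ is coercive and is zero in $H_1(\Sigma;\Z/2)$.
Then the closed orbits over the curves of $\mu$ bound an embedded Birkhoff section of genus $1 + \frac{1}{2} \sum_c (d(c)-2)$.
\end{proprecog}

A boundary component over $c$ has index $-d(c)/2$ with respect to the fibers of the unit tangent bundle.
So the condition $d(c)=2$ is our version of index $-1$.
Birkhoff's section comes from a cycle of geodesics in which each curve crosses its two neighbors once, with all signs positive.
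For a general metric this cycle need not be coercive.
However, we can enlarge one of its curves to an annulus that contains all the trapped geodesics.
The two neighbors cross this annulus in two arcs.
We call such an annulus a \textbf{block}, and the second ingredient decomposes it.

\begin{propcut}
Every block can be cut along finitely many disjoint closed geodesics, each crossing the two arcs once, into basic blocks.
\end{propcut}

A basic block has a \textbf{source} boundary and a \textbf{sink} boundary.
The model is an annulus swept out by strictly convex loops that shorten from the source to the sink.
In the model, the vectors tangent to the loops form a partial section, which a geodesic meets when it enters through the source and turns back.
These returns are counted by the crossings with $\frac12(\source-\sink)$.
A degenerate metric need not provide the loops, so we keep only the count.

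Adding these counts over the basic blocks replaces the chosen curve of the cycle by parallel geodesics with signs $+,-,+,\dots,+$.
The result is coercive.
Each new curve has $d=2$, and the signs add up to one, so the neighbors keep their values of $d$.
Thus the genus does not change, however many curves are added.

Several tools are borrowed.
The averaging in Proposition \ref{prop:recog} is that of Schwartzman and Fried \cite{Sch57, Fri82}, see also \cite{Hry20}.
Sections bounded by both lifts of a set of geodesics, with positive signs, are studied in \cite{CD16}.
We follow \cite{CKMS22, AM24} in using curve shortening to locate the boundary geodesics.
Lemma \ref{lem:empty} is an instance of the Dancer--Hess argument for order-preserving systems \cite{DH91}.
Finally, our starting configuration on a non-orientable surface gives the page of the planar open book that Oba and Ozbagci \cite{OO18} found for the canonical contact structure.

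\section{Background} \label{sec:background}

This section collects facts about geodesics on surfaces and the curve shortening flow.

\subsection{Geodesics and sections}

Throughout, $\Sigma$ is a closed connected smooth Riemannian surface.
Its geodesic flow $\phi_t$ acts on the unit tangent bundle $T^1\Sigma$ and is generated by the vector field $X$.
Geodesics have unit speed, and closed geodesics are unoriented.
Two geodesics that are tangent somewhere coincide.
So any other intersection is a transverse crossing, and persists under $C^1$-small perturbations.

An \textbf{embedded Birkhoff section} is a compact connected embedded surface $S \subset T^1\Sigma$ such that $\partial S$ is a union of closed orbits, the interior of $S$ is transverse to $X$, and every orbit segment of some fixed length meets $S$.
It is orientable, since $T^1\Sigma$ is orientable and $X$ coorients it.

A finite set $\Lambda$ of simple closed geodesics is \textbf{linked} if each member crosses another member.
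We write $K(\Lambda)$ for the union of the complete geodesics that are disjoint from the curves of $\Lambda$.

\begin{lem} \label{lem:escape}
Let $\Lambda$ be linked. Then $K(\Lambda)$ is compact.
If a closed set $Z \subset \Sigma$ contains no complete geodesic disjoint from $\Lambda$, then the geodesic segments in $Z$ that are disjoint from $\Lambda$ have bounded length.
\end{lem}
\begin{proof}
Consider a complete geodesic that is a limit of complete geodesics, or of longer and longer segments, disjoint from $\Lambda$.
It crosses no curve of $\Lambda$.
As $\Lambda$ is linked, it is not itself a curve of $\Lambda$, so it is disjoint from $\Lambda$.
Both statements now follow from the compactness of $T^1\Sigma$.
\end{proof}

\subsection{Curve shortening}

The \textbf{curve shortening flow} moves a curve by its geodesic curvature vector.
Closed geodesics are its stationary points.

\begin{thm}[\cite{Gra89, Gag90, Ang91}] \label{thm:csf}
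Let $\gamma_0$ be a smooth embedded closed curve in $\Sigma$, and let $\gamma_t$ be its maximal evolution under curve shortening.
\begin{enumerate}
    \item Each $\gamma_t$ is embedded and depends continuously on $\gamma_0$. Its length is non-increasing in $t$.
    \item Either $\gamma_t$ shrinks to a point in finite time, or it exists for all time and its curvature tends to zero with all derivatives. In the second case, every sequence of times tending to infinity has a subsequence along which $\gamma_t$ converges smoothly to a closed geodesic.
    \item Let $K$ be a compact union of geodesic segments and complete geodesics. If $\gamma_0$ is disjoint from $K$, and $\gamma_t$ never meets an endpoint of one of the segments, then $\gamma_t$ stays disjoint from $K$.
    \item If two such curves are disjoint or transverse at time zero, then at later times they have at most as many intersection points as at time zero.
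\end{enumerate}
\end{thm}

Item (3) is the strong maximum principle, applied at a first point of contact.
We call the geodesics in (2) the \textbf{limit geodesics} of $\gamma_0$.
A limit geodesic has no transverse self-crossing.
So it is either simple, or a one-sided simple geodesic traversed twice.
The second possibility is excluded if $\gamma_0$ is non-zero in $H_1(\Sigma;\Z/2)$, or if the convergence takes place in a disc or an annulus.

\begin{lem} \label{lem:straighten}
Let $\gamma_1,\dots,\gamma_n$ be embedded closed curves that are non-zero in $H_1(\Sigma;\Z/2)$ and pairwise non-homotopic.
Suppose that any two are transverse and have the least number of intersections allowed by their homotopy classes.
Then they are homotopic to simple closed geodesics with the same numbers of intersections.
\end{lem}
\begin{proof}
Evolve all the curves, and take limit geodesics along a common sequence of times.
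These are simple and distinct, hence transverse.
By Theorem \ref{thm:csf}(4), the numbers of intersections have not increased.
\end{proof}

The next lemma goes back to Birkhoff, see also \cite{CKMS22}.

\begin{lem} \label{lem:trap}
Let $\Lambda$ be linked, and let $U$ be a component of its complement that is an open disc.
If $U$ contains a complete geodesic, then it contains a simple closed geodesic.
\end{lem}
\begin{proof}
Surround the non-empty compact set $K(\Lambda) \cap U$ by an embedded circle in $U$.
By Theorem \ref{thm:csf}(3), its evolution stays in $U$ and keeps surrounding this set.
It does not shrink to a point, because each of its two sides contains a complete geodesic.
A limit geodesic crosses no curve of $\Lambda$, so it lies in $U$ and is simple.
\end{proof}

\subsection{Disjoint closed geodesics}

Cut $\Sigma$ along finitely many disjoint simple closed geodesics.
A component of the result that is an annulus is called a \textbf{geodesic annulus}.
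Its interior embeds in $\Sigma$.
Its two boundary components may map to the same geodesic, and a boundary component may cover a one-sided geodesic twice.

\begin{lem} \label{lem:area}
There is $\alpha>0$ such that, in every geodesic annulus $B$ of area less than $\alpha$, each boundary component is at most twice as long as the other.
\end{lem}
\begin{proof}
Fix a radius smaller than the convexity radius of $\Sigma$.
In a ball of this radius, the cutting curves form disjoint chords.
By compactness, two disjoint chords that both pass close to the center are nearly parallel there, uniformly over all balls.

Hence for each $\eta>0$ there is $\eta'>0$ with the following property.
Let $x \in \partial B$, and suppose that a chord enters the open half-disc of radius $\eta'$ on the inner side of $x$.
Then the geodesic leaving $x$ along the inward normal first returns to $\partial B$ within length $\eta$, at an angle within $\eta$ of $\pi/2$.
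Take $\alpha$ smaller than the area of every such half-disc.
Then this conclusion holds at every $x \in \partial B$.

Let $s$ be a boundary component, and let $h(x)$ be the return point for $x \in s$.
If $\eta$ is small, then $h$ is smooth and $|h'| \le 2$.
Moreover, the normal segments define a local diffeomorphism $s \times [0,1] \to B$ taking boundary to boundary.
Its image is open and closed, so it is onto.
The segments meet $\partial B$ only at their ends, so $h$ maps $s$ onto the other boundary component.
\end{proof}

\begin{cor} \label{cor:compact}
Let $\mathcal{C}$ be a family of pairwise disjoint simple closed geodesics.
Suppose that they are all essential in one geodesic annulus, or that they bound nested discs.
Then every sequence in $\mathcal{C}$ has a subsequence that converges smoothly to a closed geodesic.
\end{cor}
\begin{proof}
Assign to each member the area on a fixed side of it.
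This splits $\mathcal{C}$ into finitely many classes, in each of which any two members cobound an annulus of area less than $\alpha$.
By Lemma \ref{lem:area}, the lengths are bounded.
They are also bounded below by the injectivity radius.
\end{proof}

A closed disc bounded by a simple closed geodesic is \textbf{innermost} if its interior contains no simple closed geodesic.

\begin{cor} \label{cor:innermost}
Every closed disc bounded by a simple closed geodesic contains an innermost one.
\end{cor}
\begin{proof}
Inside the given disc, take a maximal nested family of discs bounded by pairwise disjoint simple closed geodesics.
Apply Corollary \ref{cor:compact} to a sequence of members whose areas tend to the infimum.
The limit bounds a disc contained in every member, and this disc is innermost by maximality.
\end{proof}

\subsection{Geodesics on the sphere}

We use two known results when $\Sigma$ is a sphere.
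The \textbf{Birkhoff annulus} of a cooriented simple closed geodesic consists of the unit vectors along it that are tangent to it or point to its positive side.

\begin{thm}[{\cite[Remark 1.1 and Theorem C]{CKMS22}}] \label{thm:ckms}
Every Riemannian 2-sphere has a simple closed geodesic with conjugate points.
If the complement of such a geodesic contains no simple closed geodesic without conjugate points, then its Birkhoff annuli are Birkhoff sections.
\end{thm}

\begin{thm}[{\cite[Theorem C]{AM24}}] \label{thm:am}
Given two disjoint simple closed geodesics on a Riemannian 2-sphere, there is a simple closed geodesic that meets each of them in exactly two points.
\end{thm}

\section{Recognition of Birkhoff sections} \label{sec:recog}

In this section we construct a Birkhoff section from a signed set of geodesics and compute its genus.

A \textbf{weighted system} is a finite formal sum $\mu = \sum b_c c$ of distinct simple closed geodesics with real weights.
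The \textbf{curves of $\mu$} are those with non-zero weight.
It is a \textbf{signed system} if their weights are all $\pm 1$.
For a geodesic segment $\zeta$ that does not run along a curve of $\mu$, and for a curve $c$ of $\mu$, we set
\[
\langle \zeta, \mu \rangle = \sum_c b_c \, \#\{t \mid \zeta(t) \in c\},
\qquad
d(c) = \sum_{c' \neq c} b_{c'} \, |c \cap c'|.
\]
We call $d(c)$ the \textbf{degree} of $c$.
The system is \textbf{coercive} if there are constants $\kappa>0$ and $C$ such that
\[
\langle \zeta, \mu \rangle \ge \kappa \len(\zeta) - C
\]
for all geodesic segments $\zeta$, except for those that run along one of finitely many closed geodesics.
The exceptions include the curves of $\mu$.

For example, the sum of the curves of a linked set $\Lambda$ is coercive whenever $K(\Lambda)$ is empty, by Lemma \ref{lem:escape}.

\begin{prop} \label{prop:recog}
Let $\mu$ be a coercive signed system that is zero in $H_1(\Sigma;\Z/2)$.
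Then the closed orbits over the curves of $\mu$ bound an embedded Birkhoff section $S$, and
\begin{equation} \label{eq:genus}
\genus(S) = 1 + \frac{1}{2} \sum_c \big( d(c)-2 \big).
\end{equation}
\end{prop}
\begin{proof}
Let $n$ be the number of curves of $\mu$, and let $L$ be the union of the $2n$ closed orbits over them.

\textit{Step 1: a map to the circle.}
Near a curve $c$, let $y$ be the signed distance to $c$.
It is defined locally, up to sign, on a tubular neighborhood $\{|y|<\rho\}$.
View $y$ as a function on $T^1\Sigma$ and put $w = Xy$.
Over $c$, the function $w$ vanishes exactly at the vectors tangent to $c$.

Choose a smooth odd function $f$ that is positive on $(0,\infty)$, equals $y$ near $0$, and equals $1$ for $y \ge \rho/2$.
Choose a smooth even function $h$ that equals $1$ near $0$ and vanishes for $|y| \ge \rho/2$.
Set
\[
z_c = f(y) - i \, h(y) \, w,
\]
and extend it by $\pm 1$ outside the neighborhood.
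Then $z_c$ is defined up to sign, and it vanishes exactly on the two orbits over $c$.
Its sign ambiguity is the pullback of the real line bundle on $\Sigma$ whose first Stiefel--Whitney class is dual to $c$.
Since $\mu$ is zero mod 2, the tensor product of these bundles is trivial.
So we obtain a smooth map
\[
F = \prod_c \left( \frac{z_c}{|z_c|} \right)^{b_c} : T^1\Sigma \setminus L \to S^1.
\]

Along an orbit outside $L$, the number $z_c$ is imaginary exactly when the geodesic crosses $c$.
At such a time $z_c = -iw$ and the real part of $Xz_c$ is $w$, so $\arg z_c$ has derivative $1$.
Hence along a segment, the change in $\arg z_c$ differs by at most $\pi$ from $\pi$ times the number of crossings with $c$.
Therefore
\begin{equation} \label{eq:winding}
\Delta \arg F \ge \pi \langle \zeta, \mu \rangle - \pi n
\end{equation}
along the lift of a segment $\zeta$.
Along a closed orbit over a curve $c' \neq c$, the change in $\arg z_c$ is exactly $\pi |c \cap c'|$, as one sees by computing the degree of $z_c^2/|z_c|^2$.

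\textit{Step 2: averaging.}
Near a component $\gamma$ of $L$ over $c$, the functions $(y,w)$ are coordinates transverse to $\gamma$.
Write $z_c = y-iw = re^{i\vartheta}$, and blow up $\gamma$ by adding the torus $\{r=0\}$.
Doing so at every component gives a compact manifold $\widehat{M}$.
Each boundary torus fibers over its orbit, and we call the fibers \textbf{meridians}.

The flow extends smoothly to $\widehat{M}$.
On the boundary it is induced by the linearized flow, so it takes meridians to meridians and preserves their orientation by $\vartheta$.
The map $F$ also extends smoothly.
On the torus over $\gamma$, it is $e^{i b_c \vartheta}$ times a factor that depends only on the point of $\gamma$.

Let $\omega = d \arg F$ and let $a(v,t) = \int_0^t \omega(X)(\phi_u v) \, du$.
By coercivity and \eqref{eq:winding}, there is $T>0$ such that $a(v,T) \ge 1$ for a dense set of $v$, hence for all $v \in \widehat{M}$.
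Define
\[
G(v) = F(v) \exp\left( \frac{i}{T} \int_0^T a(v,t) \, dt \right).
\]
Then $G$ is homotopic to $F$, and $d \arg G = \frac{1}{T} \int_0^T \phi_t^* \omega \, dt$.
It follows that
\begin{equation} \label{eq:monotone}
X \arg G \ge \frac{1}{T} \ \text{ on } \widehat{M},
\qquad
b_c \, \partial_\vartheta \arg G > 0 \ \text{ on the tori over } c.
\end{equation}

So $G$ is a fibration.
A fiber $\widehat{S}$ is transverse to $X$ and meets every orbit segment of length $2\pi T$.
It is connected, because $G$ has degree $\pm 1$ on a meridian.
By \eqref{eq:monotone}, it meets each meridian once and transversely.
Thus the blow-down map is injective on $\widehat{S}$.
It is also an immersion along $\partial \widehat{S}$: the boundary direction maps to a non-zero multiple of $X$, and an inward direction maps to a vector transverse to $L$.
The image $S$ is an embedded Birkhoff section with boundary $L$.

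\textit{Step 3: the genus.}
Remove a thin collar of the boundary from $S$.
On what remains, the tangent planes project isomorphically to $T(T^1\Sigma)/\R X$.
The fibers of $T^1\Sigma \to \Sigma$ are nowhere tangent to $X$, so they define a line field on $S$ without singularities.
By Poincar\'e--Hopf, $2\pi\chi(S)$ is the total angle through which the outward normal turns relative to this line field along the oriented boundary.

Consider the boundary component at an orbit $\gamma$ over $c$.
Its contribution does not depend on the orientation of $S$, so we orient $S$ near $\gamma$ using $(r,\vartheta)$.
The line field is the constant direction $\partial_w$, and the outward normal is close to $-\partial_r$.
So the turning angle is the change in $\vartheta$.

By \eqref{eq:monotone}, a tangent vector to $\partial\widehat{S}$ that points forward along $\gamma$ is congruent modulo $X$ to a positive multiple of $-b_c \partial_\vartheta$.
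Hence the boundary orientation is $b_c$ times the flow direction.
The degree of $F$ along this component of $\partial \widehat{S}$ is zero, since $G$ is constant on it.
Traversing it in the flow direction and using the end of Step 1, we get
\[
0 = b_c \, \Delta\vartheta + \pi \, d(c).
\]
So the turning angle along the oriented boundary is $-\pi d(c)$, and the component has index $-d(c)/2$.
There are two components over each curve, so $\chi(S) = -\sum_c d(c)$.
Since $\chi(S) = 2 - 2\genus(S) - 2n$, this is \eqref{eq:genus}.
\end{proof}

\section{Signed systems in annuli} \label{sec:blocks}

Our goal here is to account for every geodesic inside an annulus, using curves whose weights add up to zero.

\begin{defn}[Block]
A \textbf{block} is a geodesic annulus $A$ together with a set $\tau$ of one or two simple closed geodesics of $\Sigma$.
We require that $\tau$ crosses $\partial A$ transversely and meets $A$ in exactly two disjoint arcs, each joining the two boundary components.
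These arcs are the \textbf{rungs}.

A \textbf{level} is an essential simple closed geodesic of $A$ that meets each rung exactly once.
A \textbf{U-turn} at a boundary component is a geodesic segment with both endpoints on that component and with interior in the interior of $A$.
\end{defn}

The boundary components of a block are levels, and two disjoint levels cobound a smaller block.
A complete geodesic in $A$ is never tangent to a rung, because the continuation of a rung leaves $A$.
So a smooth limit of essential embedded curves that meet each rung once is a level, provided that it is a geodesic.

\begin{defn}[Basic block]
A block is \textbf{basic} if its boundary components can be labeled \textbf{source} and \textbf{sink} in such a way that:
\begin{enumerate}
    \item[(B1)] the interior of every U-turn at the sink meets the rungs at least twice, and
    \item[(B2)] the geodesic segments in the block that miss the rungs have bounded length.
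\end{enumerate}
\end{defn}

We first exhibit two kinds of basic blocks, and then show that they suffice to decompose any block.

\subsection{Basic blocks}

\begin{lem} \label{lem:empty}
A block $B$ with no level in its interior is basic.
\end{lem}
\begin{proof}
Call the boundary components $s^-$ and $s^+$, and think of $s^-$ as the bottom.
Foliate $B$ by circles $\gamma^r$, $r \in [0,1]$, going from $s^-$ to $s^+$, each of which crosses each rung once and transversely.

Let $0<r<1$.
By Theorem \ref{thm:csf}, the evolution $\gamma^r_t$ stays in the interior of $B$ and meets $\tau$ at most twice.
It is essential in $B$, so it meets each rung exactly once and does not shrink to a point.
Its limit geodesics are levels, so each of them is $s^-$ or $s^+$.
The area below $\gamma^r_t$ is continuous in $t$, so only one of the two occurs.
Thus $(0,1)$ is the disjoint union of the sets $I^\pm$ of those $r$ for which $\gamma^r_t$ converges to $s^\pm$.

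Both sets are open.
Indeed, if $r \in I^-$, then $\gamma^r_T$ lies strictly below $\gamma^r_0$ for some $T$.
For $r'$ near $r$, the curve $\gamma^{r'}_T$ also lies strictly below $\gamma^r_0$.
Then $\gamma^{r'}_{T+t}$ lies below $\gamma^r_t$ for all $t$, so $r' \in I^-$.
The argument for $I^+$ is symmetric.
After exchanging the names if necessary, we have $I^- = (0,1)$.
We label $s^-$ as the sink.

Let $K \subset B$ be a compact set, disjoint from $s^+$, that is a union of complete geodesics and of segments with endpoints on $s^-$.
For $r$ near $1$, it lies below $\gamma^r_0$.
By Theorem \ref{thm:csf}(3), it lies below $\gamma^r_t$ for all $t$.
Therefore $K \subset s^-$.
In particular, there is no U-turn at the sink, which gives (B1).

Now let $K$ be the union of the complete geodesics in $B$ that miss the rungs.
It is compact, since crossing a rung is an open condition.
It is disjoint from $\partial B$, since a complete geodesic in $B$ that touches $\partial B$ is a boundary component.
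So $K$ is empty by the previous paragraph.
If (B2) failed, a limit of longer and longer segments would lie in $K$.
\end{proof}

\begin{lem} \label{lem:thin}
Let $s$ be a level of a block $A$.
Let $B_n \subset A$ be blocks, bounded by pairs of disjoint levels that converge smoothly to $s$.
Then $B_n$ is basic for large $n$.
\end{lem}
\begin{proof}
Let $\ell$ be the length of $s$.
Take Fermi coordinates $(x,y)$ along $s$, lifted so that $x \in \R$.
The boundary components of $B_n$ are graphs of periodic functions $f_n<g_n$ that tend to zero in $C^1$.
We label the lower one as the sink.

A geodesic that makes a definite angle with the $x$-direction leaves $B_n$ quickly in both time directions, through opposite boundary components.
So there are numbers $\beta_n \to 0$ such that every geodesic segment in $B_n$ is of one of two types.
Either it is part of a segment of length at most $\beta_n$ that joins the two boundary components, or it is a graph over the $x$-axis with slope at most $\beta_n$.
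The rungs are transverse to $s$.
Hence for large $n$, a graph of the second type over an interval longer than $\ell+1$ meets both rungs in its interior.
This proves (B2).

Suppose that (B1) fails for infinitely many $n$.
Then there are U-turns at the sink that are graphs of functions $h_n$ over intervals $I_n$ of length at most $\ell+1$.
After translating by periods and passing to a subsequence, the $I_n$ converge to an interval $I$.

Geodesics that are graphs satisfy a smooth second order equation.
Its linearization at $y=0$ is the Jacobi equation of $s$.
So $g_n-f_n$ and $h_n-f_n$ solve linear second order equations whose coefficients converge uniformly to those of the Jacobi equation.
Rescale each of these two solutions so that $v^2+(v')^2=1$ at the left endpoint of $I_n$, and pass to a limit.
We obtain two non-zero Jacobi fields.

The first is non-negative on $\R$, so it has no zero.
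The second vanishes at both ends of $I$.
These ends are distinct, because the zeros of a non-zero solution are uniformly separated when the coefficients are bounded.
This contradicts Sturm's separation theorem.
\end{proof}

\begin{prop} \label{prop:cut}
Every block $A$ can be cut along finitely many disjoint levels into basic blocks.
\end{prop}
\begin{proof}
By Zorn's lemma, there is a maximal family $\mathcal{C}$ of pairwise disjoint levels that contains the boundary components.
By Corollary \ref{cor:compact}, every sequence in $\mathcal{C}$ subconverges to a level.
This level crosses no member of $\mathcal{C}$, so it belongs to $\mathcal{C}$ by maximality.
Thus $\mathcal{C}$ is compact.
The area below a level is a continuous injective function on $\mathcal{C}$, which identifies $\mathcal{C}$ with a compact subset of $\R$.

By Lemma \ref{lem:thin} and compactness, there is $\eta>0$ such that any two members at distance less than $\eta$ cobound a basic block.
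Two members that bound a complementary interval of $\mathcal{C}$ also cobound a basic block, by maximality and Lemma \ref{lem:empty}.

Choose a finite $\eta/4$-dense subset of $\mathcal{C}$ that contains the two extreme members, and the ends of all bounded complementary intervals of length at least $\eta/4$.
Two consecutive members of this subset either bound a complementary interval or are at distance less than $\eta$.
Cut along this subset.
\end{proof}

\subsection{Assembling basic blocks}

Suppose that a block $A$ has been cut into basic blocks $B_1,\dots,B_m$.
Define a weighted system on $\Sigma$ by
\[
\nu = \frac{1}{2} \sum_{j=1}^m \big( \source(B_j) - \sink(B_j) \big).
\]
Here a boundary component that covers a one-sided geodesic $c$ twice is counted as $2c$.
Each level along which we have cut receives the weight $-1$, $0$ or $1$.

\begin{prop} \label{prop:assemble}
Let $\lambda$ be a weighted system with positive weights such that:
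\begin{enumerate}
    \item every curve of $\tau$ has weight $1$ in $\lambda$,
    \item the curves of $\lambda$ include a boundary curve of some $B_j$, and cover the frontier of the image of $A$ in $\Sigma$, and
    \item the geodesic segments that miss both the image of $A$ and the curves of $\lambda$ have bounded length.
\end{enumerate}
Then $\lambda+\nu$ is coercive.
\end{prop}
\begin{proof}
Let $\zeta$ be a geodesic segment that runs along neither a curve of $\lambda$ nor a boundary curve of a $B_j$.
Cut $\zeta$ into pieces at its crossings with the boundary curves of the $B_j$.
We share each crossing between the two adjacent pieces.
A piece in $B_j$ receives $\frac12$ for each endpoint on the source and $-\frac12$ for each endpoint on the sink.

So a piece that traverses its block receives $0$, a U-turn at a source receives $1$, and a U-turn at a sink receives $-1$.
Let $p$ and $q$ be the numbers of U-turns at sources and at sinks.
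Allowing for the two ends of $\zeta$, we have
\[
\langle \zeta, \nu \rangle \ge p - q - 1.
\]
By (B1) and (1), we also have $q \le \frac12 \langle \zeta, \lambda \rangle$.
Therefore
\begin{equation} \label{eq:count}
\langle \zeta, \lambda+\nu \rangle \ge p + \tfrac12 \langle \zeta, \lambda \rangle - 1.
\end{equation}

We claim that there is $T$ such that every such segment of length $T$ meets a curve of $\lambda$ or contains a U-turn at a source.
Suppose that $\zeta$ does neither.
By (2), it lies entirely inside or entirely outside the image of $A$.
If it is outside, its length is bounded by (3).

If it is inside, then it contains no U-turn at a sink by (B1), and each piece has bounded length by (B2).
Every piece other than the first and the last traverses its block.
So $\zeta$ passes through the $B_j$ in order.
It can reverse this order only by crossing a one-sided boundary curve of $A$.
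By (2), there is a boundary curve of some $B_j$ that it does not cross, so it has at most $2m+2$ pieces.
This proves the claim.

A segment of length at least $N(T+1)$ contains $N$ disjoint subsegments of length $T$.
Each of them adds a definite amount to the right side of \eqref{eq:count}, and coercivity follows.
\end{proof}

The following lemma says that the added curves cost no genus.

\begin{lem} \label{lem:neutral}
Suppose that no boundary component of $A$ covers a one-sided geodesic.
Let $\lambda_0$ be a sum of distinct simple closed geodesics that includes the curves of $\tau$, and whose other curves miss $A$.
Let $\lambda_1$ be a combination of boundary curves of the $B_j$ with total weight one.
Assume that $\mu = \lambda_0+\lambda_1+\nu$ is a signed system.
Then for any level $s$, the systems $\mu$ and $\lambda_0+s$ have the same class in $H_1(\Sigma;\Z/2)$, and give the same value on the right side of \eqref{eq:genus}.
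\end{lem}
\begin{proof}
The system $\lambda_1+\nu$ consists of disjoint homologous levels and has total weight one.
This gives the first assertion.
Each level crosses each rung once and meets no other curve.
So every level has degree $2$ and contributes nothing to \eqref{eq:genus}, while the curves of $\lambda_0$ have the same degrees in both systems.
\end{proof}

If the two boundary components of $A$ are distinct two-sided geodesics, we can always take $\lambda_1 = \frac12 \partial A$, half of their sum.
Each of them then has weight $0$ or $1$ in $\mu$.

\section{Proof of main theorem} \label{sec:proof}

It remains to find, on each surface, a block that contains all the trapped geodesics.
We start from the following configuration.

\begin{lem} \label{lem:frame}
Suppose that $\Sigma$ is orientable of genus $g \ge 2$, or non-orientable of genus $k \ge 2$.
Then there is a set $\Gamma$ of simple closed geodesics, any two of which meet at most once, with the following properties.
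\begin{enumerate}
    \item In the orientable case, $\Gamma = \{c_1,\dots,c_{2g+2}\}$, and $c_i$ meets $c_j$ exactly when $j \equiv i \pm 1$ modulo $2g+2$.
    In the non-orientable case, $\Gamma = \{c_0,\dots,c_k\}$, the curve $c_i$ meets $c_j$ exactly when $j = i \pm 1$, and the one-sided curves are $c_0$ and $c_k$.
    \item The classes of the curves in $H_1(\Sigma;\Z/2)$ are non-zero and distinct, and their sum is zero.
    \item Every component of the complement of $\Gamma$ is an open disc with a side on $c_1$.
\end{enumerate}
\end{lem}
\begin{proof}
We first find smooth curves that satisfy (1) and (2).
In the orientable case, view $\Sigma$ as the double cover of a sphere branched at the vertices of a $(2g+2)$-gon, and take the preimages of the sides.
They generate $H_1(\Sigma;\Z/2)$.
The relations are generated by two: the even-numbered curves sum to zero, and so do the odd-numbered ones.

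In the non-orientable case, plumb together in a row a M\"obius band, $k-1$ annuli, and another M\"obius band.
The mod 2 intersection matrix of the cores has kernel spanned by $(1,\dots,1)$.
So the plumbing has two boundary components.
Capping them off gives a closed non-orientable surface of Euler characteristic $2-k$, which we identify with $\Sigma$.
The cores generate $H_1(\Sigma;\Z/2)$, and the only relation is that their sum is zero.

In both cases, Lemma \ref{lem:straighten} replaces the curves by geodesics that satisfy (1) and (2).

For (3), recall that if a connected graph carries all of $H_1(\Sigma;\Z/2)$, then its complement is a union of open discs, by Lefschetz duality.
In the non-orientable case, we apply this to $\Gamma$.
The Euler characteristic shows that there are two discs.
Since $\Gamma$ is zero mod 2, every edge has one disc on each side.

In the orientable case, we apply it to $\Gamma \setminus \{c_1\}$, and again find two discs.
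The even-numbered curves bound mod 2, so they separate the two discs from each other.
The curve $c_1$ crosses $c_2$ and $c_{2g+2}$ once each.
Hence it has one arc in each disc, and cuts that disc in two.
\end{proof}

In the sum of the curves of $\Gamma$, every two-sided curve has degree $2$ and every one-sided curve has degree $1$.
So the right side of \eqref{eq:genus} is $1$ in the orientable case and $0$ in the non-orientable case.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We consider four cases.

\textit{Case 1: $\chi(\Sigma)<0$.}
Take $\Gamma$ from Lemma \ref{lem:frame}.
Let $K = K(\Gamma)$, and let $\tau$ consist of the two curves that meet $c_1$, which are disjoint from each other.
If $K$ is empty, then the sum of the curves of $\Gamma$ is coercive, and Proposition \ref{prop:recog} finishes the proof.
So suppose that $K$ is not empty.

By Lemma \ref{lem:escape}, $K$ is a compact subset of the complementary discs, and each disc has a side on $c_1$.
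Thicken $c_1$, and push a finger into each disc to engulf the part of $K$ inside it.
This gives a smooth annulus $A_0$ that contains $c_1 \cup K$ in its interior, meets each curve of $\tau$ transversely in one spanning arc, and misses the remaining curves of $\Gamma$.

Evolve both boundary curves of $A_0$.
By Theorem \ref{thm:csf}, they cobound annuli $A_t$ that still contain $c_1 \cup K$ and miss the remaining curves.
Each boundary curve still meets each curve of $\tau$ once.
Let $s^-$ and $s^+$ be limit geodesics along a common sequence of times.
They are simple and homotopic to $c_1$, so they differ from all the other curves of $\Gamma$ by Lemma \ref{lem:frame}(2).
Hence they cross each curve of $\tau$ once and miss the remaining curves.

The geodesics $s^-$ and $s^+$ do not cross each other.
Suppose that they coincide.
Then along the sequence, the two curves of $\partial A_t$ cut $\Sigma$ into a thin annulus and a connected surface of negative Euler characteristic.
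So $A_t$ is the thin annulus, and $c_1 \cup K \subset s^+$.
This is impossible, since $K$ is non-empty and disjoint from $c_1$.
Thus $s^-$ and $s^+$ are disjoint, and cobound a block $A \supset c_1 \cup K$ with rungs on $\tau$.

Cut $A$ into basic blocks by Proposition \ref{prop:cut}.
Let $\lambda_0$ be the sum of the curves of $\Gamma$ other than $c_1$, and let $\lambda = \lambda_0 + \frac12 \partial A$.
The curves of $\lambda$ are linked.
A complete geodesic that misses both these curves and $A$ would miss $\Gamma$, and so would lie in $K \subset A$.
There is therefore none, and Lemma \ref{lem:escape} gives hypothesis (3) of Proposition \ref{prop:assemble}.
The other two hypotheses hold by construction.
So the signed system $\lambda+\nu$ is coercive.
By Lemma \ref{lem:neutral} and Proposition \ref{prop:recog}, we obtain a section of genus one if $\Sigma$ is orientable, and of genus zero otherwise.

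\textit{Case 2: $\Sigma$ is a torus or a Klein bottle.}
On the torus, Lemma \ref{lem:straighten} gives simple closed geodesics $c$ and $c'$ in the classes $(1,0)$ and $(1,2)$ that cross exactly twice, and we put $\tau = \{c'\}$.
On the Klein bottle, we take $\Gamma$ from Lemma \ref{lem:frame}, and put $c = c_1$ and $\tau = \{c_0,c_2\}$.
Let $\lambda_0$ be the sum of the curves of $\tau$.
In both cases, $\lambda_0+c$ is zero mod 2, and cutting $\Sigma$ along $c$ gives a block.

Cut this block into basic blocks, and let $s$ be the sink of one of them.
The weight of $s$ in $\nu$ is $-1$ or $0$, so $\lambda_0+s+\nu$ is a signed system.
The block maps onto $\Sigma$, so Proposition \ref{prop:assemble} applies to $\lambda = \lambda_0+s$.
Lemma \ref{lem:neutral} and Proposition \ref{prop:recog} give genus one on the torus and genus zero on the Klein bottle.

\textit{Case 3: $\Sigma$ is a sphere.}
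If no two simple closed geodesics are disjoint, then Theorem \ref{thm:ckms} provides an embedded annular section.
Otherwise, Corollary \ref{cor:innermost} provides two disjoint innermost discs $D_0$ and $D_1$.
By Theorem \ref{thm:am}, there is a simple closed geodesic $\delta$ that crosses each $\partial D_i$ exactly twice.
The annulus $A$ between the discs is a block with $\tau = \{\delta\}$.
Cut it into basic blocks, and put $\lambda = \delta + \frac12 \partial A$.

The curve $\delta$ cuts each $D_i$ into two half-discs.
By Lemma \ref{lem:trap}, no open half-disc contains a complete geodesic, because $D_i$ is innermost.
So Lemma \ref{lem:escape} and Proposition \ref{prop:assemble} show that $\lambda+\nu$ is coercive.
Every curve of this signed system has degree $2$, and Proposition \ref{prop:recog} gives genus one.

\textit{Case 4: $\Sigma$ is a projective plane.}
Let $c$ be a shortest non-contractible loop.
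It is a one-sided simple closed geodesic, and its complement is an open disc $U$.
If $U$ contains a simple closed geodesic, let $D \subset U$ be an innermost disc.
Identify $\Sigma$ smoothly with the round projective plane, so that $c$ is the line polar to a point $q$, and so that $D$, if it exists, is a round disc centered at $q$.

Let $\gamma^r$, $r \in [0,\pi]$, be the pencil of lines through $q$.
Each line crosses $c$ once and $\partial D$ twice.
Their evolutions $\gamma^r_t$ in the given metric exist for all time.
They lift to a continuous family of oriented embedded circles in the double cover, in which the circle for $r=\pi$ is the reverse of the circle for $r=0$.
A lift of $q$ cannot lie on the same side of all these circles.
So for every $t$, some $\gamma^r_t$ passes through $q$.

Suppose first that $D$ exists.
The sets $\{r \mid \gamma^r_t \cap D \neq \emptyset\}$ are closed and non-empty, and they decrease with $t$ by Theorem \ref{thm:csf}(3).
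Take $r$ in their intersection, and let $\delta$ be a limit geodesic of $\gamma^r$.
Then $\delta$ is simple and one-sided, and it meets $D$.
It therefore differs from $c$ and is not contained in $D$.
By Theorem \ref{thm:csf}(4), it crosses $c$ exactly once and $\partial D$ exactly twice.

Cutting along $c$ and $\partial D$ gives a block $A$ with $\tau = \{\delta\}$, one of whose boundary components covers $c$ twice.
Cut it into basic blocks, and put $\lambda = \delta + \frac12 \partial D$.
As in Case 3, $\mu = \lambda+\nu$ is coercive.
The weight of $c$ in $\mu$ is $\pm 1$, and the weight of $\partial D$ is $0$ or $1$.
So $\mu$ is a signed system, and it is congruent to $c+\delta = 0$ in $H_1(\Sigma;\Z/2)$.

The contractible curves of $\mu$ have degree $2$, and $d(c)=1$.
Along each of the two rungs, the contributions of $\nu$ cancel and $\frac12 \partial D$ contributes $\frac12$.
So $d(\delta)=1$, and Proposition \ref{prop:recog} gives genus zero.

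Suppose finally that $U$ contains no simple closed geodesic.
We claim that some one-sided simple closed geodesic $\delta$ crosses $c$ exactly once.
Any limit geodesic of a $\gamma^r$ that differs from $c$ will do.
If there is none, then the lengths of the $\gamma^r_t$ decrease to the length of $c$, uniformly in $r$ by Dini's theorem.
Applying the Arzel\`a--Ascoli theorem to those $\gamma^r_t$ that pass through $q$, we obtain a shortest non-contractible loop $\delta$ through $q$.
It is a one-sided simple closed geodesic different from $c$, and so it meets $c$.
If they met at two points, then exchanging homotopic arcs would produce a shortest non-contractible loop with a corner.
This proves the claim.

The complement of $c \cup \delta$ consists of two open discs in $U$.
By Lemma \ref{lem:trap}, they contain no complete geodesic.
So $c+\delta$ is coercive.
It is zero mod 2 and both degrees are $1$, so Proposition \ref{prop:recog} gives genus zero.
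\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:almost}]
Let $S$ be the section from Theorem \ref{thm:main}.
On $T^1\Sigma \setminus \partial S$, the flow is orbit equivalent to the suspension of the first return map of the interior of $S$.
This map extends to a homeomorphism of the end compactification of the interior, which is a torus or a sphere.
The finitely many added points suspend to finitely many closed orbits.
\end{proof}

\end{document}
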